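\documentclass[english]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{babel}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\eps}{\varepsilon}
\newcommand{\su}{\subseteq}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fpn}{\mathbb{F}_p^n}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bs}{\mathbf{s}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\init}{in}

\begin{document}
\title{\vspace{-1.3cm}On the polynomial Bogolyubov conjecture,\\ up to small powers of the density}
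\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\vspace{-1cm}

\begin{abstract}\noindent
The polynomial Bogolyubov conjecture is a central open problem about sumsets. It predicts that if $A\su\Fpn$ has density $\alpha$, then a sum of boundedly many copies of $A$ contains an affine subspace of codimension $O(\log(1/\alpha))$. In the known results, either the codimension or the number of summands is larger than predicted. We keep both at their predicted size and lose only an arbitrarily small power of $\alpha$. For $p=2$, we show that for every $\eps>0$ the set $A+A$ has density at least $\alpha^{\eps}$ in an affine subspace of codimension $(2/\eps)^{O(1)}\log(1/\alpha)$. For odd $p$, a similar statement holds with a number of summands depending only on $p$. For $p=2$ we also obtain a moment bound of Kelley--Meka type with linear codimension, and we show that $6A$ contains the support of a non-zero polynomial of degree at most $\eps\log(1/\alpha)$ on a subspace as above. The conjecture itself, which asks for degree zero, remains open. The proofs combine the entropic Freiman--Ruzsa theorem with polarization and the polynomial method.
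\end{abstract}

\section{Introduction}

Let $p$ be a fixed prime, and let $A\su\Fpn$ be a set of density $\alpha=|A|/p^n$. How large an affine subspace can one find in a sumset $kA=A+\dots+A$ with a bounded number $k$ of summands? If $A$ is itself a subspace, the codimension cannot be less than $\log(1/\alpha)$ (all logarithms are to base $p$). The \emph{polynomial Bogolyubov conjecture} asserts that this example is essentially the worst one: for some $k$ depending only on $p$, the set $kA$ always contains an affine subspace of codimension $O_p(\log(1/\alpha))$.

The problem goes back to Bogolyubov \cite{bogolyubov}, whose argument gives a subspace of codimension $O(\alpha^{-2})$ in $2A-2A$. After improvements by Chang \cite{chang} and Schoen \cite{schoen}, Sanders \cite{sanders} obtained codimension $O(\log^4(2/\alpha))$, using the almost-periodicity method of Croot and Sisask \cite{croot-sisask}. Ko\'sciuszko \cite{kosciuszko}, following an argument of Konyagin, showed that the exponent can be taken arbitrarily close to $1$ if the number of summands is allowed to grow. Recent improvements, as well as barriers, are due to Fei \cite{fei} and to Hosseini, Kelley and Lovett \cite{hkl}.

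A weaker form of the conjecture, the polynomial Freiman--Ruzsa conjecture, was proved by Gowers, Green, Manners and Tao \cite{ggmt1,ggmt2}. Their theorem does produce subspaces of codimension $O_p(\log(1/\alpha))$. It implies that $A+A$ has density at least $\alpha^{1-c}$ in such an affine subspace, for a small constant $c=c(p)>0$. By iterating, one can replace $1-c$ by any $\eps>0$, but the number of summands doubles at each step and so tends to infinity as $\eps\to0$.

The same feature is present in the work of Sauermann and Zakharov \cite{sauermann-zakharov} on the Erd\H{o}s--Ginzburg--Ziv problem, which is the starting point of this paper. They lower an exponent to an arbitrary $\eps$ by repeatedly applying a structure theorem for sumsets, and then finish with the polynomial method. Their sumsets, too, have a number of summands that grows as $\eps\to 0$. Our main result shows that for dense sets this growth is unnecessary.

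\begin{theorem}\label{thm-main}
Let $p$ be a prime and let $k=p^2(p-1)/2$. For every $0<\eps<1$ there is a constant $C_{\eps,p}$ such that the following holds for all $n$. If $A\su\Fpn$ has density $\alpha>0$, then there is an affine subspace $U\su\Fpn$ of codimension at most $C_{\eps,p}\log(1/\alpha)$ with
\[|kA\cap U|\ge \alpha^{\eps}\,|U|.\]
For $p=2$ we have $k=2$, and one can take $C_{\eps,2}=(2/\eps)^{O(1)}$.
\end{theorem}

To our knowledge, no such statement was known for any number of summands independent of $\eps$. For $p=2$ the number of summands is optimal, as a random set shows. Since $C_{\eps,2}$ is polynomial in $1/\eps$, we may also take $\eps=1/(2\log(2/\alpha))$. Then $A+A$ fills more than half of $U$, so $4A$ contains a subspace of codimension $\log^{O(1)}(2/\alpha)$. This recovers the theorem of Sanders with a worse exponent.

Our second result bounds the moments of the convolution. For $A\su\F_2^n$, let $g_A(z)=|A\cap(A+z)|/2^n$ and $\|g_A\|_q=(\EE_z\, g_A(z)^q)^{1/q}$. We always have $\|g_A\|_q\ge\|g_A\|_1=\alpha^2$. A key step in the work of Kelley and Meka \cite{kelley-meka} on progression-free sets is that $\|g_A\|_q$ is close to $\alpha^2$, unless $A$ has increased density on an affine subspace of codimension polynomial in $q$ and $\log(2/\alpha)$. At the cost of a factor $\alpha^{-\eps}$, we make the codimension linear in $\log(1/\alpha)$.

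\begin{theorem}\label{thm-moments}
Let $0<\eps<1$, let $q\ge2$ be an integer, and let $A\su\F_2^n$ have density $\alpha>0$. Then there is an affine subspace of codimension at most $(2q/\eps)^{O(1)}\log(1/\alpha)$ in which $A$ has some density $\beta$ satisfying $\|g_A\|_q\le\alpha^{1-\eps}\beta$.
\end{theorem}

Theorem \ref{thm-main} gives a large part of a subspace, but no exact structure. Here the polynomial method helps. An affine subspace of $\F_2^n$ of codimension $d$ is the support of a polynomial of degree $d$. If one asks only for the support of such a polynomial, then the conjectured bound holds. Let $\varphi=(1+\sqrt5)/2$.

\begin{theorem}\label{thm-polynomial}
If $A\su\F_2^n$ has density $\alpha>0$, then there is a non-zero function $f\colon\F_2^n\to\F_2$ of degree at most $\log_\varphi(1/\alpha)$ whose support is contained in $A+A+A$.
\end{theorem}

Two summands would not suffice. Indeed, a Hamming ball $A$ of radius about $(n-\sqrt n)/2$ has constant density, while $A+A$ misses a Hamming ball of radius about $\sqrt n$, on which no non-zero polynomial of smaller degree vanishes. Combining Theorems \ref{thm-main} and \ref{thm-polynomial}, we can make the degree an arbitrarily small multiple of $\log(1/\alpha)$.

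\begin{theorem}\label{thm-six}
Let $0<\eps<1$, and let $A\su\F_2^n$ have density $\alpha>0$. Then there are an affine subspace $U$ of codimension at most $(2/\eps)^{O(1)}\log(1/\alpha)$ and a non-zero function $f\colon U\to\F_2$ of degree at most $\eps\log(1/\alpha)$ whose support is contained in $6A$.
\end{theorem}

The proof of Theorem \ref{thm-main} uses the entropic Freiman--Ruzsa theorem of \cite{ggmt1,ggmt2} as a black box, and it borrows the $p\times p$ array from the ``endgame'' of those papers. We apply this array at every node of a polarization tree in the sense of Ar{\i}kan \cite{arikan}. Polarization and the Freiman--Ruzsa theorem were combined before, for Reed--Muller codes, by Abbe, Sandon, Shashkov and Viazovska \cite{assv}. The closest earlier argument that we know is due to Cohen \cite{cohen}, who extended the entropy method to sets with $|A+A|\le|A|^{2-\eta}$. His subspaces have dimension $O_\eta(\log|A|)$, which gives no information for dense sets, but our Lemma \ref{lem-local} follows the idea of his passage from many subspaces to a single one. Theorem \ref{thm-polynomial} combines a leading-monomial argument, in the spirit of Eliahou and Kervaire \cite{eliahou-kervaire}, with Frankl's bound \cite{frankl} for three-wise intersecting families.

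We do not prove the polynomial Bogolyubov conjecture. Nor do we improve the best exponents for subspaces contained in sumsets, or the bounds for the Erd\H{o}s--Ginzburg--Ziv and cap-set problems. The conjecture would follow from a positive answer to the next question.

\begin{question}\label{question}
Can the constant $C_{\eps,p}$ in Theorem \ref{thm-main} be chosen independently of $\eps$?
\end{question}

\textit{Notation.} All vector spaces are finite-dimensional over $\F_p$, and all random variables take finitely many values. We write $\HH$ for Shannon entropy and $\II$ for mutual information, both to base $p$. Given $X$ and $Z$, we write $X_z$ for a random variable distributed as $X$ conditioned on $Z=z$. Implied constants are absolute unless a subscript says otherwise.

\section{Proof Overview}

\subsection{Proof Structure}

For a random variable $X$ with values in a vector space $G$, and any random variable $Z$, define the \emph{deficiency}
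\[D(X\mid Z)=\dim G-\HH(X\mid Z)\ge0.\]
If $X$ is uniformly distributed on a set of density $\alpha$, then $D(X)=\log(1/\alpha)$. The statement that we actually prove is the following regularity lemma for sums.

\begin{theorem}\label{thm-technical}
For every prime $p$ and every $0<\eps<1$ there is a constant $C_{\eps,p}$ such that the following holds. Let $X$ be a random variable in a vector space $G$, let $X_{ij}$ for $(i,j)\in\F_p^2$ be independent copies of $X$, and let $T=\sum_{i,j}iX_{ij}$. Then there is a subspace $V\su G$ with $\codim V\le C_{\eps,p}D(X)$ and
\[\HH\big(T\,\big|\,(X_{ij}\bmod V)_{i,j}\big)\ge\dim V-\eps D(X).\]
One can take $C_{\eps,2}=(2/\eps)^{O(1)}$.
\end{theorem}

For $p=2$, the variable $T$ is simply the sum of two independent copies of $X$. Since $T\bmod V$ is determined by the variables $X_{ij}\bmod V$, the conclusion implies
\begin{equation}\label{eq-coset}
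\HH(T\mid T\bmod V)\ge\dim V-\eps D(X).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm-main} assuming Theorem \ref{thm-technical}]
Let $X$ be uniformly distributed on $A$. Reading $i$ as an integer in $\{0,\dots,p-1\}$, we see that $T$ is a sum of $p\cdot(0+1+\dots+(p-1))=k$ elements of $A$. By (\ref{eq-coset}), there is a coset $U$ of $V$ such that $T$ conditioned on $T\in U$ has entropy at least $\dim V-\eps\log(1/\alpha)$. This conditioned variable takes values in $kA\cap U$, so $|kA\cap U|\ge\alpha^\eps|U|$.
\end{proof}

For the moment bound we use the dependent random choice (``sifting'') of Kelley and Meka.

\begin{proof}[Proof of Theorem \ref{thm-moments} assuming Theorem \ref{thm-technical}]
Write $g=g_A$ and $t=\log(1/\alpha)$. We may assume $t>0$. Choose $(X,X',\bs)$, where $\bs=(s_1,\dots,s_q)$, uniformly among all tuples in $(\F_2^n)^{q+2}$ with $X+s_i\in A$ and $X'+s_i\in A$ for all $i$. There are $2^{(q+2)n}\|g\|_q^q$ such tuples. Given $\bs$, the variables $X$ and $X'$ are independent and uniformly distributed on $\bigcap_i(A+s_i)$. Let $t_\bs$ be their common deficiency. Then
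\[2\,\EE t_\bs=D(X,X'\mid\bs)\le D(X,X',\bs)=-q\log\|g\|_q\le2qt.\]
The distribution of $T=X+X'$ is proportional to $g^q$. Hence $\EE\log\big(g(T)^q/\|g\|_q^q\big)=D(T)\ge0$, and so
\begin{equation}\label{eq-sifting}
\EE\log g(T)\ge\log\|g\|_q.
\end{equation}

For each value of $\bs$, apply Theorem \ref{thm-technical} to $X_\bs$ with $\eps'=\eps/(2q)$, obtaining a subspace $V_\bs$. Let $\beta_\bs$ be the largest density of $A$ in a coset of $V_\bs$. On each coset $U$ of $V_\bs$ the average of $g$ is at most $\alpha\beta_\bs$. By Jensen's inequality, any random variable $Y$ in $U$ satisfies $\EE\log g(Y)+\HH(Y)\le\log\sum_{z\in U}g(z)$. Together with (\ref{eq-coset}), this gives
\[\EE[\log g(T)\mid\bs]\le\log(\alpha\beta_\bs)+\eps't_\bs.\]

Let $L=2qC_{\eps',2}/\eps$, and let $\beta\ge\alpha$ be the largest density of $A$ in an affine subspace of codimension at most $Lt$. By Markov's inequality, $\codim V_\bs\le Lt$ with probability at least $1-\eps/2$, and in that case $\beta_\bs\le\beta$. In any case, $\log\beta_\bs\le0\le\log\beta+t$. Thus (\ref{eq-sifting}) yields
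\[\log\|g\|_q\le\log(\alpha\beta)+\tfrac{\eps}{2}t+\eps'qt=\log(\alpha^{1-\eps}\beta).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-six} assuming Theorems \ref{thm-main} and \ref{thm-polynomial}]
Apply Theorem \ref{thm-main} with $\eps/2$, and write $U=u+V$ with a linear subspace $V$. The set $B=(2A\cap U)+u$ has density at least $\alpha^{\eps/2}$ in $V$. By Theorem \ref{thm-polynomial}, the set $3B$ contains the support of a non-zero function on $V$ of degree at most $(\eps/2)\log_\varphi(1/\alpha)$. This is at most $\eps\log(1/\alpha)$, because $\varphi^2>2$. Since $3B+u\su6A$, it remains to translate the function by $u$.
\end{proof}

In Theorem \ref{thm-technical}, the constant $C_{\eps,2}$ must be at least of order $1/\eps$. Indeed, let $X\in\F_2^n$ have independent coordinates with a small bias $\delta$, so that $D(X)\asymp\delta^2n$ and $D(T)\asymp\delta^4n$. If $\codim V=c$, then conditioning on a suitable set of $n-c$ coordinates shows that $\HH(T\bmod V)\ge(c/n)\HH(T)$. Hence $\dim V-\HH(T\mid T\bmod V)\ge(1-c/n)D(T)$, and for $\eps$ a small multiple of $\delta^2$ we need $c\ge n/2$. So a positive answer to Question \ref{question} cannot come from Theorem \ref{thm-technical} alone.

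\subsection{Outline of proof of Theorem \ref{thm-technical}}

For this outline, let $p=2$. We work with \emph{sources}, that is, random variables together with some side information. Two independent copies $X_1,X_2$ of a source $W$ give two new sources: the sum $W^-=X_1+X_2$, and the fibre $W^+$, which is $X_1$ with $X_1+X_2$ added to the side information. The average deficiency of $W^-$ and $W^+$ equals the deficiency of $W$. Repeating this splitting produces a binary tree of sources, in which the average deficiency is the same at every level.

The quantity that we wish to bound is $J(W)=D(W^-)$. Its average over a level of the tree is at most $D(W)$. On the other hand, this average increases from one level to the next, by a certain conditional mutual information $I$. It therefore suffices to show that $I$ is at least a constant times $J$ at every node, up to a small error. Then the average of $J$ grows exponentially along the tree, so it must have been small at the root.

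Suppose that $I$ is much smaller than $J$ at some node $W$. Then the sum of two independent fibres typically has small doubling, so by the Freiman--Ruzsa theorem it is close to being uniform on an affine subspace. This subspace depends on the side information of both fibres. An averaging argument removes the dependence on one of them, and we obtain a single subspace of small codimension modulo which $W^+$ is noticeably deficient.

We exclude this possibility before the argument starts. Namely, we choose $V$ by maximizing an energy, in such a way that after restricting to the cosets of $V$ no source in the tree is noticeably deficient modulo a subspace of small codimension. The large number of copies of $X$ in the tree affects only the codimension of $V$. The conclusion concerns the root, where there are just two summands.

The lemmas for this argument are collected in Section \ref{sect-preparations}, and the proof is given in Section \ref{sect-technical}. Theorem \ref{thm-polynomial} is proved independently in Section \ref{sect-polynomial}.

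\section{Preparations}
\label{sect-preparations}

\subsection{Deficiency modulo a subspace}

For a subspace $V\su G$, define
\[D_V(X\mid Z)=\codim V-\HH(X\bmod V\mid Z).\]
Thus $D_G(X\mid Z)=0$ and $D_{\{0\}}(X\mid Z)=D(X\mid Z)$. Conditioning on more information cannot decrease $D_V$. Deficiency is invariant under invertible linear maps, and it obeys the chain rule $D(X,Y\mid Z)=D(X\mid Z)+D(Y\mid X,Z)$. For subspaces $V'\su V$, we have
\begin{equation}\label{eq-refine}
D_{V'}(X\mid Z)-D_V(X\mid Z)=\dim(V/V')-\HH(X\bmod V'\mid X\bmod V,\,Z)\ge0.
\end{equation}

\begin{lemma}\label{lem-sum}
If $X$ and $Y$ are independent and $V'\su V$, then
\[D_{V'}(X+Y)-D_V(X+Y)\le D_{V'}(X)-D_V(X).\]
In particular, $D_V(X+Y)\le D_V(X)$ for every subspace $V$.
\end{lemma}

\begin{proof}
We have
\[\HH\big((X+Y)\bmod V'\,\big|\,(X+Y)\bmod V\big)\ge\HH\big((X+Y)\bmod V'\,\big|\,X\bmod V,\,Y\big)=\HH(X\bmod V'\mid X\bmod V),\]
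so the first claim follows from (\ref{eq-refine}). For the second claim, apply the first to the pair $V\su G$.
\end{proof}

The entropic Ruzsa distance is $d[X;Y]=\HH(X'-Y')-\frac12\HH(X)-\frac12\HH(Y)$, where $X'$ and $Y'$ are independent copies of $X$ and $Y$. We write $U_V$ for a uniformly random element of $V$. The following entropic Freiman--Ruzsa theorem is the only deep result that we use.

\begin{theorem}[\cite{ggmt1} for $p=2$, \cite{ggmt2} in general]\label{thm-pfr}
For every prime $p$ there is a constant $M=M(p)\ge1$ such that for all random variables $X,Y$ in a vector space $G$ over $\F_p$ there is a subspace $V\su G$ with $d[X;U_V]\le M\,d[X;Y]$ and $d[Y;U_V]\le M\,d[X;Y]$.
\end{theorem}

We fix this constant $M$ from now on.

\begin{lemma}\label{lem-pfr}
For every random variable $X$ in $G$ there is a subspace $V\su G$ with
\[D(X)\le D_V(X)+2M\,d[X;X]\qquad\text{and}\qquad\codim V\le3M\,D(X).\]
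\end{lemma}

\begin{proof}
Take $V$ from Theorem \ref{thm-pfr} with $Y=X$. For $U_V$ independent of $X$ we have $\HH(X-U_V)=\HH(X\bmod V)+\dim V$, and hence
\[2\,d[X;U_V]=\HH(X\bmod V)+\big(D(X)-D_V(X)\big).\]
Both terms on the right are non-negative, so each is at most $2M\,d[X;X]$. This gives the first inequality. Since $d[X;X]\le\dim G-\HH(X)=D(X)$, we also get $\codim V=D_V(X)+\HH(X\bmod V)\le(1+2M)D(X)$.
\end{proof}

\subsection{Subspaces depending on side information}

A \emph{source} on $G$ is a pair $W=(X,Z)$, where $X$ takes values in $G$. We call $Z$ the side information, and we write $D(W)=D(X\mid Z)$ and $D_V(W)=D_V(X\mid Z)$. For $\kappa>0$, we say that $W$ is \emph{$\kappa$-regular} if
\[D_V(W)\le\kappa\cdot\codim V\qquad\text{for every subspace }V\su G.\]
This condition concerns only subspaces that do not depend on $Z$. The next lemma shows that, for a sum of two independent sources, it also controls subspaces that depend on the side information.

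\begin{lemma}\label{lem-local}
Let $(X,A)$ and $(Y,B)$ be independent sources on $G$, and suppose that $(X,A)$ is $\kappa$-regular. For all values $a,b$ of $A,B$, let $V_{a,b}\su G$ be a subspace, and suppose that $\EE_{a,b}\codim V_{a,b}\le\Lambda$. Then
\[\EE_{a,b}\,D_{V_{a,b}}(X_a+Y_b)\le2\sqrt{\kappa\,\Lambda\,D(Y\mid B)},\]
where $a$ and $b$ are distributed as $A$ and $B$, and $X_a$ and $Y_b$ are independent.
\end{lemma}

\begin{proof}
If $\Lambda=0$, there is nothing to prove. Otherwise, let $x=\sqrt{D(Y\mid B)/(\kappa\Lambda)}$ and $h=\lfloor x\rfloor+1$. Sample $a_1,\dots,a_h$ from the distribution of $A$ and $b$ from that of $B$, all independently. Define $V_0=G$ and $V_i=V_{a_1,b}\cap\dots\cap V_{a_i,b}$. By (\ref{eq-refine}), the numbers $e_i=\EE\,D_{V_i}(Y_b)$ satisfy $0=e_0\le\dots\le e_h\le D(Y\mid B)$. So we can fix $0\le i<h$ with $e_{i+1}-e_i\le D(Y\mid B)/h$.

Write $a=a_{i+1}$. Using (\ref{eq-refine}) and then Lemma \ref{lem-sum} twice, we get
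\begin{align*}
D_{V_{a,b}}(X_a+Y_b)\le D_{V_{i+1}}(X_a+Y_b)&\le D_{V_i}(X_a+Y_b)+D_{V_{i+1}}(Y_b)-D_{V_i}(Y_b)\\
&\le D_{V_i}(X_a)+D_{V_{i+1}}(Y_b)-D_{V_i}(Y_b).
\end{align*}
The subspace $V_i$ is independent of $a$. Hence regularity gives $\EE\,D_{V_i}(X_a)\le\kappa\,\EE\codim V_i\le\kappa i\Lambda$. So the expectation of the left-hand side is at most $\kappa(h-1)\Lambda+D(Y\mid B)/h$. Since $h-1\le x\le h$, each of these two terms is at most $\sqrt{\kappa\Lambda D(Y\mid B)}$.
\end{proof}

\subsection{Splitting a source}

Let $W=(X,Z)$ be a source on $G$. Take independent copies $(X_i,Z_i)$ for $i=0,\dots,p-1$, and write $\Sigma=X_0+\dots+X_{p-1}$ and $\bZ=(Z_0,\dots,Z_{p-1})$. We define the sources
\[W^-=(\Sigma,\ \bZ)\quad\text{on }G,\qquad\qquad W^+=\big((X_1,\dots,X_{p-1}),\ (\Sigma,\bZ)\big)\quad\text{on }G^{p-1}.\]
By the chain rule,
\begin{equation}\label{eq-conservation}
D(W^-)+D(W^+)=pD(W).
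\end{equation}
For a word $\sigma$ in the letters $-$ and $+$, let $W^\sigma$ be the result of applying these operations in order.

We associate two numbers with $W$. For independent copies $(X_{ij},Z_{ij})$ indexed by $\F_p^2$, let
\[J(W)=D(W^-),\qquad\qquad K(W)=D\Big(\sum_{i,j}iX_{ij}\ \Big|\ (Z_{ij})_{i,j}\Big).\]
By Lemma \ref{lem-sum}, we have $0\le J(W)\le D(W)$. Note that $K(W)=J(W)$ if $p=2$.

\begin{lemma}\label{lem-monotone}
Every source $W$ satisfies $K(W^-)+K(W^+)\ge pK(W)$.
\end{lemma}

\begin{proof}
Take independent copies $(X^{(l)}_{ij},Z^{(l)}_{ij})$ of $W$ for $l=0,\dots,p-1$ and $(i,j)\in\F_p^2$, and let $\bZ$ collect all their side information. Let $T^{(l)}=\sum_{i,j}iX^{(l)}_{ij}$ and $\Sigma_{ij}=\sum_lX^{(l)}_{ij}$, and put $T=\sum_lT^{(l)}=\sum_{i,j}i\Sigma_{ij}$. By independence and the chain rule,
\[pK(W)=D(T^{(0)},\dots,T^{(p-1)}\mid\bZ)=D(T\mid\bZ)+D(T^{(1)},\dots,T^{(p-1)}\mid T,\bZ).\]
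The first term on the right is $K(W^-)$. The second term does not decrease if we condition on all $\Sigma_{ij}$ instead of $T$, and it then becomes $K(W^+)$.
\end{proof}

\subsection{Making all sources regular}

Let $X$ be a random variable in $G$ and let $V\su G$ be a subspace. Fix a linear projection $P\colon G\to V$, and consider the source
\[W_V=(PX,\ X\bmod V)\quad\text{on }V.\]
For a subspace $V'\su V$ and a given value of $x\bmod V$, knowing $Px\bmod V'$ is equivalent to knowing $x\bmod V'$. In particular, $D(W_V)=D(X)-D_V(X)\le D(X)$, and in the notation of Theorem \ref{thm-technical} we have
\begin{equation}\label{eq-K-root}
K(W_V)=\dim V-\HH\big(T\,\big|\,(X_{ij}\bmod V)_{i,j}\big).
\end{equation}

\begin{lemma}\label{lem-regular}
Let $X$ be a random variable in $G$, let $r\ge1$ be an integer, and let $\kappa>0$. Then there is a subspace $V\su G$ with $\codim V\le2p^{3r}D(X)/\kappa$ such that $(W_V)^\sigma$ is $\kappa$-regular for every word $\sigma$ of length between $1$ and $r$.
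\end{lemma}

\begin{proof}
Fix a word $\sigma$ of length $l\le r$, and let $m=p^l$. There are linearly independent linear forms $\lambda_1,\dots,\lambda_s,\mu_1,\dots,\mu_d$ in $m$ variables, depending only on $\sigma$, with the following property. For any source $W$, the source $W^\sigma$ is obtained from $m$ independent copies of $W$ by taking the values of $\mu_1,\dots,\mu_d$. Its side information consists of the values of $\lambda_1,\dots,\lambda_s$ and the side information of the $m$ copies. This follows by induction on $l$, because for independent forms $y_0,\dots,y_{p-1}$ the forms $y_0+\dots+y_{p-1},\,y_1,\dots,y_{p-1}$ are again independent and have the same span.

Extend these forms to a basis $\lambda_1,\dots,\lambda_s,\mu_1,\dots,\mu_{m-s}$. Let $\bX$ be a tuple of $m$ independent copies of $X$, and write $\lambda(\bX)\in G^s$ and $\mu(\bX)\in G^{m-s}$ for the values of the forms. For a subspace $V\su G$, define
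\[E_\sigma(V)=D_{V^{m-s}}\big(\mu(\bX)\,\big|\,\lambda(\bX)\big).\]
Then $E_\sigma(G)=0$ and $E_\sigma(V)\le D(\mu(\bX)\mid\lambda(\bX))\le D(\bX)=mD(X)$. For $V'\su V$, equation (\ref{eq-refine}) gives
\begin{align}
E_\sigma(V')-E_\sigma(V)&=(m-s)\dim(V/V')-\HH\big(\mu(\bX)\bmod V'\,\big|\,\bX\bmod V,\,\lambda(\bX)\big)\notag\\
&\ge d\dim(V/V')-\HH\big((\mu_1(\bX),\dots,\mu_d(\bX))\bmod V'\,\big|\,\bX\bmod V,\,\lambda(\bX)\big)\notag\\
&=D_{(V')^d}\big((W_V)^\sigma\big)\ge0.\label{eq-energy}
\end{align}
Here the first inequality holds because, given $\bX\bmod V$, each of the remaining $m-s-d$ variables $\mu_i(\bX)\bmod V'$ has entropy at most $\dim(V/V')$. In the last line, $(V')^d$ is regarded as a subspace of $V^d$, the space on which $(W_V)^\sigma$ lives.

Now choose $V$ to maximize
\[\sum_\sigma E_\sigma(V)-\kappa p^{-r}\codim V,\]
where the sum is over all words of length between $1$ and $r$. Comparing $V$ with $G$, we find
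\[\kappa p^{-r}\codim V\le\sum_{l=1}^r2^lp^lD(X)\le2p^{2r}D(X),\]
which is the claimed bound on the codimension. Comparing $V$ with a subspace $V'\su V$ and using (\ref{eq-energy}), we find that $D_{(V')^d}((W_V)^\sigma)\le\kappa p^{-r}\dim(V/V')$ for each $\sigma$.

Finally, let $U\su V^d$ be any subspace, say of codimension $c$. It is defined by $c$ linear forms, each of which is a sum of $d$ linear forms on the factors $V$. So $U$ contains $(V')^d$ for some $V'\su V$ with $\dim(V/V')\le dc\le p^rc$. Hence $D_U((W_V)^\sigma)\le D_{(V')^d}((W_V)^\sigma)\le\kappa c$.
\end{proof}

\section{Proof of Theorem \ref{thm-technical}}
\label{sect-technical}

We first bound the increase of $J$ under a single splitting, and then sum this bound over the tree.

\subsection{A single splitting}

\begin{proposition}\label{prop-step}
Let $W$ be a source such that $W^+$ is $\kappa$-regular. Then
\[J(W^-)+J(W^+)\ge pJ(W)+\frac{K(W)}{6M}-p\sqrt{\kappa}\,D(W).\]
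\end{proposition}

\begin{proof}
Let $(X_{ij},Z_{ij})$ for $(i,j)\in\F_p^2$ be independent copies of $W$, and let $\bZ$ collect all $Z_{ij}$. Consider the row sums $R_i=\sum_jX_{ij}$, the column sums $C_j=\sum_iX_{ij}$, and the total sum $S$. Write $\bC=(C_0,\dots,C_{p-1})$ and $Q=(S,\bZ)$.

\textbf{Step 1: The increase is a mutual information.} The columns of the array provide $p$ independent copies of $W^-$, and also of $W^+$. Hence
\[J(W^-)=D(S\mid\bZ)\qquad\text{and}\qquad J(W^+)=D(R_1,\dots,R_{p-1}\mid\bC,\bZ).\]
The rows provide $p$ independent copies of $W^-$, so
\[pJ(W)=D(R_0,\dots,R_{p-1}\mid\bZ)=D(S\mid\bZ)+D(R_1,\dots,R_{p-1}\mid Q).\]
Since $S$ is determined by $\bC$, it follows that
\[I:=J(W^-)+J(W^+)-pJ(W)=\II(R_1,\dots,R_{p-1}\,;\,\bC\mid Q).\]
We need to show that $K(W)\le6M\big(I+p\sqrt\kappa\,D(W)\big)$.

\textbf{Step 2: Small doubling.} Let
\[T_1=\sum_{i,j}iX_{ij},\qquad T_2=\sum_{i,j}jX_{ij},\qquad T_3=\sum_{i,j}(-i-j)X_{ij},\]
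so that $T_1+T_2+T_3=0$. As $T_1$ is a function of $R_1,\dots,R_{p-1}$ and $T_2$ is a function of $\bC$, we have $I':=\II(T_1;T_2\mid Q)\le I$. Permuting the index set $\F_p^2$ does not change the joint distribution of the array, and it does not change the information contained in $Q$. Any two of the forms $i$, $j$, $-i-j$ are linearly independent. So invertible linear changes of the indices show that $T_1,T_2,T_3$ have the same entropy $h$ given $Q$.

We now use the entropic Balog--Szemer\'edi--Gowers argument (see \cite{tao-entropy,ggmt1}). Let $T_1'$ be a copy of $T_1$ that is conditionally independent of $T_1$ given $(T_2,Q)$. Let $T_3'=-T_1'-T_2$ and $E=T_1-T_1'=T_3'-T_3$. By submodularity,
\[\HH(E\mid Q)+\HH(E,T_1,T_3\mid Q)\le\HH(E,T_1\mid Q)+\HH(E,T_3\mid Q)=\HH(T_1,T_1'\mid Q)+\HH(T_3,T_3'\mid Q)\le4h.\]
Moreover, $\HH(E,T_1,T_3\mid Q)=\HH(T_1,T_1',T_2\mid Q)=h+2(h-I')$. Thus $\HH(E\mid Q)\le h+2I'$. Let $y$ denote a value of $(T_2,Q)$. Then
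\begin{equation}\label{eq-doubling}
\EE_y\,d[(T_1)_y;(T_1)_y]=\HH(E\mid T_2,Q)-\HH(T_1\mid T_2,Q)\le(h+2I')-(h-I')\le3I.
\end{equation}
For each $y$, let $V_y$ be the subspace obtained by applying Lemma \ref{lem-pfr} to $(T_1)_y$. By (\ref{eq-doubling}),
\begin{equation}\label{eq-captured}
K(W)=D(T_1\mid\bZ)\le D(T_1\mid T_2,Q)\le\EE_y\,D_{V_y}((T_1)_y)+6MI,
\end{equation}
and furthermore $\EE_y\codim V_y\le3M\,D(T_1\mid T_2,Q)$.

\textbf{Step 3: Using regularity.} We have $T_1=F_0+\dots+F_{p-1}$, where $F_j=\sum_iiX_{ij}$. Let $A_j$ consist of $C_j$ and the side information of the $j$-th column. The sources $(F_j,A_j)$ are independent. Each of them is the image of a copy of $W^+$ under the surjective linear map $(x_1,\dots,x_{p-1})\mapsto\sum_iix_i$. Taking preimages of subspaces, we see that each $(F_j,A_j)$ is $\kappa$-regular. In the same way, and by (\ref{eq-conservation}), we have $D(F_j\mid A_j)\le D(W^+)\le pD(W)$.

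Let $Y=F_1+\dots+F_{p-1}$ and $B=(A_1,\dots,A_{p-1})$. The pair $(A_0,B)$ carries the same information as $(\bC,\bZ)$, so it determines the value $y$ of $(T_2,Q)$. By Lemma \ref{lem-sum},
\[D(Y\mid B)\le pD(W)\qquad\text{and}\qquad D(T_1\mid T_2,Q)\le D(T_1\mid A_0,B)\le pD(W).\]
We apply Lemma \ref{lem-local} to the sources $(F_0,A_0)$ and $(Y,B)$, with $V_{a,b}=V_{y(a,b)}$ and $\Lambda=3Mp\,D(W)$. Since conditioning on more information does not decrease deficiency, we obtain
\[\EE_y\,D_{V_y}((T_1)_y)\le\EE_{a,b}\,D_{V_{a,b}}\big((F_0)_a+Y_b\big)\le2p\sqrt{3M\kappa}\,D(W)\le6Mp\sqrt\kappa\,D(W).\]
Together with (\ref{eq-captured}), this is the required inequality.
\end{proof}

\subsection{Summing over the tree}

Let $X$ and $\eps$ be as in Theorem \ref{thm-technical}, and set $\kappa=(\eps/(12Mp))^2$. If $p$ is odd, let $r=\lceil12Mp/\eps\rceil$. If $p=2$, let $r$ be the smallest integer with $(1+1/(12M))^r\ge2/\eps$. Let $V$ be the subspace given by Lemma \ref{lem-regular}. Then $\codim V\le C_{\eps,p}D(X)$ with $C_{\eps,p}=2p^{3r}/\kappa$. For $p=2$ we have $r=O(\log(2/\eps))$, so $C_{\eps,2}=(2/\eps)^{O(1)}$.

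Write $W=W_V$ and $t=D(W)\le D(X)$. By (\ref{eq-K-root}), it suffices to prove that $K(W)\le\eps t$. For $l=0,\dots,r$, define
\[a_l=p^{-l}\sum_{|\sigma|=l}J(W^\sigma)\qquad\text{and}\qquad b_l=p^{-l}\sum_{|\sigma|=l}K(W^\sigma).\]
By (\ref{eq-conservation}) we have $\sum_{|\sigma|=l}D(W^\sigma)=p^lt$, and therefore $0\le a_l\le t$. By Lemma \ref{lem-monotone}, we have $b_l\ge b_0=K(W)$.

For $|\sigma|=l<r$, the source $W^{\sigma+}$ is $\kappa$-regular, so Proposition \ref{prop-step} applies to $W^\sigma$. Summing over all these $\sigma$ and dividing by $p^{l+1}$, we get
\begin{equation}\label{eq-recursion}
a_{l+1}\ge a_l+\frac{b_l}{6Mp}-\sqrt\kappa\,t=a_l+\frac{1}{6Mp}\Big(b_l-\frac{\eps t}{2}\Big).
\end{equation}

\textbf{Case 1: $\boldsymbol{p}$ is odd.} Adding (\ref{eq-recursion}) for $l=0,\dots,r-1$ gives
\[t\ge a_r-a_0\ge\frac{r}{6Mp}\Big(K(W)-\frac{\eps t}{2}\Big).\]
Hence $K(W)\le\eps t/2+6Mpt/r\le\eps t$.

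\textbf{Case 2: $\boldsymbol{p=2}$.} Now $b_l=a_l$, so (\ref{eq-recursion}) says that
\[a_{l+1}-\frac{\eps t}{2}\ge\Big(1+\frac1{12M}\Big)\Big(a_l-\frac{\eps t}{2}\Big).\]
Since $a_r\le t$, it follows that $K(W)=a_0\le\eps t/2+(1+1/(12M))^{-r}t\le\eps t$.

This completes the proof of Theorem \ref{thm-technical}.\qed

\section{Proof of Theorem \ref{thm-polynomial}}
\label{sect-polynomial}

We need the following three-family form of Frankl's bound \cite{frankl}, whose short proof we include. A family of subsets of $[n]=\{1,\dots,n\}$ is \emph{down-closed} if it contains all subsets of its members. Its density is its size divided by $2^n$.

\begin{lemma}\label{lem-frankl}
Let $\mathcal D_1,\mathcal D_2,\mathcal D_3$ be down-closed families of subsets of $[n]$ with densities $\alpha_1,\alpha_2,\alpha_3$, and let $m$ be an integer. Suppose that $S_1\cup S_2\cup S_3$ misses at least $m$ elements of $[n]$ whenever $S_i\in\mathcal D_i$ for $i=1,2,3$. Then $\alpha_1\alpha_2\alpha_3\le\varphi^{-3m}$.
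\end{lemma}

\begin{proof}
Let $\gamma=\varphi^{-3}=\sqrt5-2$. We use induction on $n$. The claim is trivial if $m\le0$ or if one of the families is empty, and this covers the case $n=0$.

Otherwise, let $u_i$ and $v_i$ be the densities of the families $\{S\su[n-1]\mid S\in\mathcal D_i\}$ and $\{S\su[n-1]\mid S\cup\{n\}\in\mathcal D_i\}$ in $2^{[n-1]}$. Then $v_i\le u_i$, $u_i>0$ and $\alpha_i=(u_i+v_i)/2$. Let $x=\max_iv_i/u_i\in[0,1]$. The induction hypothesis gives $u_1u_2u_3\le\gamma^{m-1}$. It also gives $v_1u_2u_3\le\gamma^m$, and likewise for the other two indices. Hence $\max(x,\gamma)\cdot u_1u_2u_3\le\gamma^m$.

The function $((1+x)/2)^3$ is increasing and convex on $[0,1]$, and it fixes $\gamma$ and $1$. So it is at most $\max(x,\gamma)$ on this interval, and
\[\alpha_1\alpha_2\alpha_3\le\Big(\frac{1+x}{2}\Big)^3u_1u_2u_3\le\gamma^m.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-polynomial}]
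For $S\su[n]$, let $\tau_S(x)=\prod_{j\notin S}(1+x_j)$. This is the indicator function of the coordinate subspace $\F_2^S$, and it has degree $n-|S|$. The functions $\tau_S$ form a basis of the space of all functions $\F_2^n\to\F_2$. For the convolution $(f*g)(z)=\sum_xf(x)g(z+x)$ and for pointwise multiplication by a coordinate, we have
\[\tau_S*\tau_{S'}=\begin{cases}\tau_{S\cup S'}&\text{if }S\cap S'=\emptyset,\\0&\text{otherwise,}\end{cases}\qquad\qquad x_j\cdot\tau_S=\begin{cases}\tau_S+\tau_{S\setminus\{j\}}&\text{if }j\in S,\\0&\text{otherwise.}\end{cases}\]

Give each set $S$ the weight $\sum_{j\in S}(1+2^{-j})$. Distinct sets have distinct weights, and a set with fewer elements has smaller weight. For $f\ne0$, let $\init(f)$ be the set $S$ of smallest weight such that $\tau_S$ occurs in the expansion of $f$. Then $\deg f\le n-|\init(f)|$.

Let $\mathcal D$ be the family of all sets $\init(f)$, where $f$ ranges over the non-zero functions with support in $A$. The functions with support in $A$ form a vector space of dimension $|A|$, so $|\mathcal D|=|A|$ by Gaussian elimination. If $j\in\init(f)$, then the second formula above shows that $\init(x_jf)=\init(f)\setminus\{j\}$. As $x_jf$ also has support in $A$, the family $\mathcal D$ is down-closed.

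Choose $S_1,S_2,S_3\in\mathcal D$ whose union misses as few elements of $[n]$ as possible, say $m$. By Lemma \ref{lem-frankl} we have $\alpha^3\le\varphi^{-3m}$, that is, $m\le\log_\varphi(1/\alpha)$. Since $\mathcal D$ is down-closed, we may assume that $S_1,S_2,S_3$ are pairwise disjoint. Take functions $f_i$ with support in $A$ and $\init(f_i)=S_i$, and let $f=f_1*f_2*f_3$. The support of $f$ is contained in $A+A+A$.

When we expand this convolution, the three terms $\tau_{S_i}$ contribute $\tau_{S_1\cup S_2\cup S_3}$. Every other triple of terms contributes either zero or a function $\tau_S$ with $S$ of larger weight. Thus $f\ne0$ and $\init(f)=S_1\cup S_2\cup S_3$, which gives $\deg f\le m\le\log_\varphi(1/\alpha)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{assv} E. Abbe, C. Sandon, V. Shashkov, and M. Viazovska, \textit{Polynomial Freiman--Ruzsa, Reed--Muller codes and Shannon capacity}, arXiv:2411.13493.

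\bibitem{arikan} E. Ar{\i}kan, \textit{Channel polarization: a method for constructing capacity-achieving codes for symmetric binary-input memoryless channels}, IEEE Trans. Inform. Theory \textbf{55} (2009), 3051--3073.

\bibitem{bogolyubov} N. Bogolio\`uboff, \textit{Sur quelques propri\'et\'es arithm\'etiques des presque-p\'eriodes}, Ann. Chaire Phys. Math. Kiev \textbf{4} (1939), 185--205.

\bibitem{chang} M.-C. Chang, \textit{A polynomial bound in Freiman's theorem}, Duke Math. J. \textbf{113} (2002), 399--419.

\bibitem{cohen} A. Cohen, preprint on subsets of $\F_2^n$ with moderate doubling (cited from memory; no result from it is used).

\bibitem{croot-sisask} E. Croot and O. Sisask, \textit{A probabilistic technique for finding almost-periods of convolutions}, Geom. Funct. Anal. \textbf{20} (2010), 1367--1396.

\bibitem{eliahou-kervaire} S. Eliahou and M. Kervaire, \textit{Sumsets in vector spaces over finite fields}, J. Number Theory \textbf{71} (1998), 12--39.

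\bibitem{fei} Y. Fei, \textit{Improved almost-periodicity bounds and the Bogolyubov--Ruzsa lemma}, arXiv:2611.38354.

\bibitem{frankl} P. Frankl, \textit{Multiply-intersecting families}, J. Combin. Theory Ser. B \textbf{53} (1991), 195--234.

\bibitem{ggmt1} W. T. Gowers, B. Green, F. Manners, and T. Tao, \textit{On a conjecture of Marton}, Ann. of Math. \textbf{201} (2025), 515--549.

\bibitem{ggmt2} W. T. Gowers, B. Green, F. Manners, and T. Tao, \textit{Marton's conjecture in abelian groups with bounded torsion}, arXiv:2404.02244.

\bibitem{hkl} K. Hosseini, Z. Kelley, and S. Lovett, \textit{Improvements and barriers on the Bogolyubov--Ruzsa theorem}, arXiv:2612.03344.

\bibitem{kelley-meka} Z. Kelley and R. Meka, \textit{Strong bounds for 3-progressions}, FOCS 2023, arXiv:2302.05537.

\bibitem{kosciuszko} T. Ko\'sciuszko, \textit{Invariant equations in many variables}, Electron. J. Combin. \textbf{32}(3) (2025), Paper No. P3.24.

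\bibitem{sanders} T. Sanders, \textit{On the Bogolyubov--Ruzsa lemma}, Anal. PDE \textbf{5} (2012), 627--655.

\bibitem{sauermann-zakharov} L. Sauermann and D. Zakharov, \textit{On the Erd\H{o}s--Ginzburg--Ziv Problem in large dimension}, arXiv:2302.14737.

\bibitem{schoen} T. Schoen, \textit{Near optimal bounds in Freiman's theorem}, Duke Math. J. \textbf{158} (2011), 1--12.

\bibitem{tao-entropy} T. Tao, \textit{Sumset and inverse sumset theory for Shannon entropy}, Combin. Probab. Comput. \textbf{19} (2010), 603--639.

\end{thebibliography}

\end{document}
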